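\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\crit}{crit}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\ran}{ran}
\newcommand{\chang}{\twoheadrightarrow}
\newcommand{\KH}{\mathrm{KH}}
\newcommand{\GCH}{\mathrm{GCH}}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\rest}{\mathbin{\restriction}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Chang's Conjecture and Kurepa families]{Chang's Conjecture and Kurepa Families at Singular Cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

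\begin{abstract}
We prove that at a singular strong limit cardinal of countable cofinality, Chang's Conjecture is equivalent to the failure of Kurepa's Hypothesis. We deduce that a strongly compact cardinal implies instances of Chang's Conjecture in $\ZFC$, and that $(\aleph_{\omega+1},\aleph_\omega)\chang(\aleph_1,\aleph_0)$ is consistent relative to a strongly compact cardinal $\kappa$ for which $\kappa^{+\omega}$ is a strong limit.
\end{abstract}
\maketitle

\section{Introduction}

The L\"owenheim--Skolem theorem lets us prescribe the size of an elementary submodel. Prescribing the size of a distinguished predicate at the same time is much harder, and the assertion that this can be done is known as Chang's Conjecture.

\begin{definition}
Let $\nu<\lambda$ be infinite cardinals. The relation $(\lambda^+,\lambda)\chang(\nu^+,\nu)$ holds if every structure with universe $\lambda^+$, in a countable language, has an elementary substructure $M$ with $|M|=\nu^+$ and $|M\cap\lambda|=\nu$.
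\end{definition}

The classical obstruction to this relation is a large family of sets with few traces on small sets. We write $\mathcal F\rest X=\{A\cap X\mid A\in\mathcal F\}$.

\begin{definition}
Let $\tau\leq\lambda$ be uncountable cardinals. $\KH(\tau,\lambda)$ says that there is $\mathcal F\subseteq\mathcal P(\lambda)$ of size $\lambda^+$ such that $|\mathcal F\rest X|<\tau$ for every $X\subseteq\lambda$ with $|X|<\tau$.

\emph{Kurepa's Hypothesis at $\lambda$}, $\KH_\lambda$, says that there is $\mathcal F\subseteq\mathcal P(\lambda)$ of size $\lambda^+$ such that $|\mathcal F\rest X|\leq|X|$ for every infinite $X\subseteq\lambda$ with $|X|<\lambda$.
\end{definition}

It is easy to see that $(\lambda^+,\lambda)\chang(\nu^+,\nu)$ refutes $\KH(\nu^+,\lambda)$. For $\lambda=\aleph_1$ the converse is far from true. Silver obtained the failure of $\KH_{\aleph_1}$ from an inaccessible cardinal, whereas $(\aleph_2,\aleph_1)\chang(\aleph_1,\aleph_0)$ implies that $0^\#$ exists (see \cite{Jech,Kanamori}).

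Both principles have a long history at $\aleph_\omega$. Erd\H os and Hajnal \cite[Problem 19/E]{EH} asked whether, under $\GCH$, there is a family of $\aleph_{\omega+1}$ countable subsets of $\aleph_\omega$ with countably many traces on each countable set. Todor\v cevi\'c \cite{Todorcevic}, improving a result of Prikry, derived $\KH_{\aleph_\omega}$ from $\square_{\aleph_\omega}$. In the other direction, Levinski, Magidor and Shelah \cite{LMS} proved that $(\aleph_{\omega+1},\aleph_\omega)\chang(\aleph_1,\aleph_0)$ is consistent with $\GCH$, and this relation rules out such families \cite{Todorcevic,Golshani}. More recently Wu \cite{Wu} placed the failure of $\KH(\aleph_{n+1},\aleph_\omega)$ between Chang's Conjecture and the non-existence of good scales. For related work see \cite{KMS,BCLMVV}.

Our main result is that at singular cardinals the easy implication can be reversed. Kurepa families are the only obstruction to Chang's Conjecture.

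\begin{theorem*}
Let $\lambda$ be a singular strong limit cardinal of countable cofinality and let $\nu<\lambda$ be infinite. Then
\[(\lambda^+,\lambda)\chang(\nu^+,\nu)\quad\Longleftrightarrow\quad\neg\KH(\nu^+,\lambda).\]
If $\aleph_\omega$ is a strong limit, then the following are equivalent:
\begin{enumerate}
\item $(\aleph_{\omega+1},\aleph_\omega)\chang(\aleph_1,\aleph_0)$.
\item $\KH_{\aleph_\omega}$ fails.
\item Every family of $\aleph_{\omega+1}$ countable subsets of $\aleph_\omega$ has an uncountable subfamily with countable union.
\end{enumerate}
\end{theorem*}

A version of this theorem holds in every cofinality (Theorem~\ref{thm: main}).

The equivalence gives a new way to obtain Chang's Conjecture. The earlier consistency proofs start from an elementary embedding $j$ and use a pointwise image of $j$ as the required submodel, so they need that image to be a set in the target model. This is how Hayut \cite{Hayut} reduced the hypothesis of \cite{LMS} to a $(+\omega+1)$-subcompact cardinal $\kappa$ with $\kappa^{+\omega}$ a strong limit, and it is also the starting point of \cite{EH2018,EH2021}. Hayut asked whether a strongly compact cardinal suffices \cite[Question~1]{Hayut}. He also pointed out that it was not known whether strong compactness implies any instance of Chang's Conjecture. Statement (3) above only requires us to \emph{cover} a pointwise image, and we obtain the following.

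\begin{theorem*}
Let $\kappa$ be strongly compact.
\begin{enumerate}
\item For every strong limit $\lambda>\kappa$ with $\cf\lambda<\kappa$ there are unboundedly many $\nu<\kappa$ such that $(\lambda^+,\lambda)\chang(\nu^+,\nu)$.
\item If $\kappa^{+\omega}$ is a strong limit, then $(\aleph_{\omega+1},\aleph_\omega)\chang(\aleph_1,\aleph_0)$ holds in a generic extension.
\end{enumerate}
\end{theorem*}

Thus Hayut's question has a positive answer under the assumption on cardinal arithmetic that appears in his own theorem. We have not been able to remove that assumption. Without it we obtain $(\beth_\omega^+,\beth_\omega)\chang(\aleph_1,\aleph_0)$.

All arguments are in $\ZFC$. We write $j[A]$ for the pointwise image of $A$ under $j$, and $H(\chi)$ for the collection of sets of hereditary cardinality less than $\chi$.

Section~\ref{sec: equivalents} contains the equivalence and its consequences at $\aleph_\omega$. In Section~\ref{sec: consistency} we derive Chang's Conjecture from ultrafilters and bring it down to $\aleph_\omega$.

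\section{Combinatorial equivalents of Chang's Conjecture}\label{sec: equivalents}

From now on $\lambda$ is a singular strong limit cardinal, $\theta=\cf\lambda$, and $\langle\kappa_i\mid i<\theta\rangle$ is an increasing sequence of regular cardinals above $\theta$ which is cofinal in $\lambda$. Put
\[H=\bigcup_{i<\theta}H(\kappa_i^+).\]
Since $\lambda$ is a strong limit, $|H|=\lambda$.

\begin{definition}
A \emph{list on $\lambda$} is a sequence $\vec B=\langle B_\gamma\mid\gamma<\lambda^+\rangle$ of subsets of $\lambda$, each of size at most $\theta$. Let $\tau$ be a regular cardinal with $\theta<\tau<\lambda$. A set $Z\subseteq\lambda^+$ is \emph{$\tau$-crowded} for $\vec B$ if
\[|Z|=\tau\qquad\text{and}\qquad\Big|\bigcup_{\gamma\in Z}B_\gamma\Big|<\tau.\]
The list is \emph{$\tau$-sparse} if it has no $\tau$-crowded set.
\end{definition}

The word ``sparse'' is taken from \cite{KMS}. The underlying set $\lambda$ may be replaced by any set of the same size, and we will often use $H$. A $\tau$-sparse list repeats each entry fewer than $\tau$ times, so it has $\lambda^+$ distinct entries.

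For countable cofinality, a sparse list gives a Kurepa family by a standard argument.

\begin{lemma}\label{lem: branches}
Suppose that $\theta=\omega$ and that $\vec B$ is a list on $\lambda$. There is a family $\mathcal F$ of countable subsets of $\lambda$ which witnesses $\KH(\tau,\lambda)$ for every $\tau$ such that $\vec B$ is $\tau$-sparse.
\end{lemma}
\begin{proof}
We work with $\lambda^{<\omega}$ in place of $\lambda$. Choose $f_\gamma\colon\omega\to\lambda$ with $B_\gamma\subseteq\ran f_\gamma$. Let $A_\gamma=\{f_\gamma\rest n\mid n<\omega\}$ and $\mathcal F=\{A_\gamma\mid\gamma<\lambda^+\}$.

Suppose that $\vec B$ is $\tau$-sparse. Each function occurs as $f_\gamma$ fewer than $\tau$ times, so $|\mathcal F|=\lambda^+$. Let $X\subseteq\lambda^{<\omega}$ have size less than $\tau$, and let $Y=\bigcup_{s\in X}\ran s$. If $A_\gamma\cap X$ is infinite then $B_\gamma\subseteq Y$, and this happens for fewer than $\tau$ ordinals $\gamma$. The remaining traces are finite subsets of $X$. So $|\mathcal F\rest X|<\tau$.
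\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm: main}
Let $\lambda$ be a singular strong limit cardinal and let $\tau$ be regular with $\cf\lambda<\tau<\lambda$. The following are equivalent:
\begin{enumerate}
\item Every structure with universe $\lambda^+$, in a language of size less than $\tau$, has an elementary substructure $M$ with $|M|=\tau$ and $|M\cap\lambda|<\tau$.
\item There is no $\tau$-sparse list on $\lambda$.
\end{enumerate}
\end{theorem}

The content is the implication from (2) to (1). A crowded set is easily arranged to consist of ordinals each of which generates few elements of $\lambda$. The difficulty is that different members of the set may together generate many. We deal with this by building a list in which each entry describes the entries before it, and by using the crowded set that ends as early as possible.

\begin{proof}
Assume (1) and let $\vec B$ be a list. Choose functions $h_i\colon\lambda^+\to\lambda$, for $i<\theta$, such that $B_\gamma\subseteq\{h_i(\gamma)\mid i<\theta\}$ for all $\gamma$. If $M\prec\langle\lambda^+,h_i\rangle_{i<\theta}$ is as in (1), then $\bigcup_{\gamma\in M}B_\gamma\subseteq M\cap\lambda$. So $M$ is $\tau$-crowded.

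Now assume (2), and let $\mathcal A$ be a structure on $\lambda^+$ in a language of size less than $\tau$. Fix Skolem functions for $\mathcal A$ and write $\Sk(X)$ for the Skolem hull of $X$. The hull of a finite set has size less than $\tau$. For every $\gamma<\lambda^+$ fix a bijection $e_\gamma\colon|\gamma|\to\gamma$, and for $i<\theta$ let $I_{\gamma,i}=|\gamma|\cap\kappa_i$.

By recursion on $\gamma<\lambda^+$ we define a function $b_\gamma$ with domain $\theta$. Its value at $i$ is the triple $b_\gamma(i)=\langle F_{\gamma,i},P_{\gamma,i},E_{\gamma,i}\rangle$, where:
\begin{itemize}
\item $F_{\gamma,i}$ is the function on $[I_{\gamma,i}]^{<\omega}$ given by $F_{\gamma,i}(a)=\Sk(e_\gamma[a])\cap\kappa_i$.
\item $P_{\gamma,i}$ is the function on $I_{\gamma,i}\times i$ given by $P_{\gamma,i}(\xi,m)=b_{e_\gamma(\xi)}(m)$.
\item $E_{\gamma,i}=\{(m,\xi,\zeta)\in\theta\times I_{\gamma,i}\times I_{\gamma,i}\mid b_{e_\gamma(\xi)}(m)=b_{e_\gamma(\zeta)}(m)\}$.
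\end{itemize}
Thus $P_{\gamma,i}$ records the values of earlier functions at the coordinates $m<i$, while $E_{\gamma,i}$ records only the equalities between those values, but at all coordinates.

By induction on $\gamma$ we have $b_\gamma(i)\in H(\kappa_i^+)$ for all $i$. Indeed, $E_{\gamma,i}\subseteq\kappa_i^3$, and $F_{\gamma,i}$ and $P_{\gamma,i}$ are functions of size at most $\kappa_i$ with values in $H(\kappa_i^+)$. So the sets
\[B_\gamma=\{b_\gamma(i)\mid i<\theta\}\subseteq H\]
form a list, and by (2) this list has a $\tau$-crowded set. Choose a $\tau$-crowded set $Z$ for which $\sup Z$ is as small as possible. Its first $\tau$ elements also form a $\tau$-crowded set, so we may assume that $Z$ has order type $\tau$. Every $\gamma\in Z$ is then smaller than $\sup Z$, and therefore
\begin{equation}\label{eq: minimal}
\text{if $\gamma\in Z$, then no subset of $\gamma$ is $\tau$-crowded.}\tag{$*$}
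\end{equation}
Let $Y=\bigcup_{\gamma\in Z}B_\gamma$, so that $|Y|<\tau$. We will show that $M=\Sk(Z)$ is as required in (1). Clearly $M\prec\mathcal A$ and $|M|=\tau$.

\smallskip\noindent\emph{Step 1: there is $S\subseteq\lambda$ with $|S|<\tau$ such that, whenever $\gamma\in Z$, $i<\theta$, $\xi\in I_{\gamma,i}$ and $e_\gamma(\xi)\in Z$,}
\begin{equation}\label{eq: closure}
\forall m<\theta\ \ \exists\zeta\in S\ \ (m,\xi,\zeta)\in E_{\gamma,i}.\tag{$**$}
\end{equation}

For $\gamma\in Z$, $m<k<\theta$ and $y\in Y$, consider the least $\zeta$ with $P_{\gamma,k}(\zeta,m)=y$, if there is one. Let $S$ be the set of all ordinals that arise in this way. Each of them is determined by the triple $(b_\gamma(k),m,y)\in Y\times\theta\times Y$. Hence $|S|<\tau$.

Let $\gamma,i,\xi$ be as in the statement and let $m<\theta$. Since $e_\gamma(\xi)\in Z$, the value $y=b_{e_\gamma(\xi)}(m)$ belongs to $Y$. Pick $k<\theta$ above $i$ and $m$. Then $P_{\gamma,k}(\xi,m)=y$. The least $\zeta$ with $P_{\gamma,k}(\zeta,m)=y$ belongs to $S$. It also belongs to $I_{\gamma,i}$, because $\zeta\leq\xi$. So $(m,\xi,\zeta)\in E_{\gamma,i}$.

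\smallskip\noindent\emph{Step 2: there is $C\subseteq\lambda$ with $|C|<\tau$ such that $Z\cap\gamma\subseteq e_\gamma[C]$ for every $\gamma\in Z$.}

For $\gamma\in Z$ and $i<\theta$, let $C_{\gamma,i}$ be the set of all $\xi$ which satisfy \eqref{eq: closure}. If $\xi\in C_{\gamma,i}$ then, by the definition of $E_{\gamma,i}$,
\[B_{e_\gamma(\xi)}\subseteq\bigcup\{B_{e_\gamma(\zeta)}\mid\zeta\in S\cap I_{\gamma,i}\}.\]
The set on the right does not depend on $\xi$, and its size is at most $|S|\cdot\theta<\tau$. If $C_{\gamma,i}$ had a subset of size $\tau$, the image of that subset under $e_\gamma$ would be a $\tau$-crowded subset of $\gamma$, contrary to \eqref{eq: minimal}. So $|C_{\gamma,i}|<\tau$.

The set $C_{\gamma,i}$ is computed from $S$ and $E_{\gamma,i}$, so it is determined by $b_\gamma(i)\in Y$. Consequently there are at most $|Y|$ distinct sets $C_{\gamma,i}$. Since $\tau$ is regular, their union $C$ has size less than $\tau$. Finally, let $\beta<\gamma$ be in $Z$. Then $\xi=e_\gamma^{-1}(\beta)$ lies in some $I_{\gamma,i}$, and $\xi\in C_{\gamma,i}$ by Step~1.

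\smallskip\noindent\emph{Step 3: $|M\cap\lambda|<\tau$.}

Let $\alpha\in M\cap\lambda$. Choose a finite $s\subseteq Z$ with $\alpha\in\Sk(s)$, and choose $\gamma\in Z$ with $s\subseteq\gamma$. By Step~2 the set $a=e_\gamma^{-1}[s]$ is a finite subset of $C$. If $i$ is so large that $a\cup\{\alpha\}\subseteq\kappa_i$, then $\alpha\in F_{\gamma,i}(a)$. The set $F_{\gamma,i}(a)$ has size less than $\tau$, and it is determined by the pair $(b_\gamma(i),a)\in Y\times[C]^{<\omega}$. So $M\cap\lambda$ is covered by fewer than $\tau$ sets of size less than $\tau$.
\end{proof}

\begin{corollary}\label{cor: kurepa}
Let $\theta\leq\nu<\lambda$. If there is no $\nu^+$-sparse list on $\lambda$, then $(\lambda^+,\lambda)\chang(\nu^+,\nu)$. If $\theta=\omega$, the following are equivalent:
\begin{enumerate}
\item $(\lambda^+,\lambda)\chang(\nu^+,\nu)$.
\item $\KH(\nu^+,\lambda)$ fails.
\item There is no $\nu^+$-sparse list on $\lambda$.
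\end{enumerate}
\end{corollary}
\begin{proof}
For the first assertion, expand a given structure by constants for the ordinals below $\nu$ and apply Theorem~\ref{thm: main} with $\tau=\nu^+$. This also shows that (3) implies (1). By Lemma~\ref{lem: branches}, (2) implies (3).

Assume (1), and let $\langle A_\gamma\mid\gamma<\lambda^+\rangle$ be distinct subsets of $\lambda$. Take $M$ of size $\nu^+$, with $|M\cap\lambda|=\nu$, which is closed under the function $(\beta,\gamma)\mapsto\min(A_\beta\mathbin{\triangle}A_\gamma)$. The sets $A_\gamma$ for $\gamma\in M$ have distinct traces on $M\cap\lambda$. So (2) holds.
\end{proof}

Counterexamples for different values of $\tau$ can be merged into one. In Section~\ref{sec: consistency} this takes the place of the Erd\H os--Rado argument of \cite{Hayut}.

\begin{lemma}\label{lem: merge}
Let $T$ be a set of regular cardinals in the interval $(\theta,\lambda)$. Suppose that for each $\tau\in T$ there is a $\tau$-sparse list on $\lambda$. Then there is one list on $\lambda$ which is $\tau$-sparse for all $\tau\in T$.
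\end{lemma}
\begin{proof}
Let $\vec B^\tau$ be $\tau$-sparse. Define
\[c_\gamma(i)=\langle B^\tau_\gamma\cap\kappa_i\mid\tau\in T\cap\kappa_i\rangle\in H,\qquad B_\gamma=\{c_\gamma(i)\mid i<\theta\}.\]
Suppose that $\tau\in T$ and that $Z$ is $\tau$-crowded for $\vec B$. Then there are fewer than $\tau$ sets of the form $B^\tau_\gamma\cap\kappa_i$ with $\gamma\in Z$ and $\kappa_i>\tau$. Each of them has size at most $\theta$, and their union is $\bigcup_{\gamma\in Z}B^\tau_\gamma$. So $Z$ is $\tau$-crowded for $\vec B^\tau$, a contradiction.
\end{proof}

\begin{corollary}\label{cor: full kurepa}
Suppose that $\theta=\omega$. Then $\KH_\lambda$ holds if and only if $(\lambda^+,\lambda)\chang(\nu^+,\nu)$ fails for every infinite $\nu<\lambda$.
\end{corollary}
\begin{proof}
A family witnesses $\KH_\lambda$ exactly when it witnesses $\KH(\nu^+,\lambda)$ for all infinite $\nu<\lambda$. Now combine Corollary~\ref{cor: kurepa} with Lemmas~\ref{lem: merge} and~\ref{lem: branches}.
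\end{proof}

\subsection{The case of \texorpdfstring{$\aleph_\omega$}{aleph omega}}

At $\aleph_\omega$ the various instances of Chang's Conjecture turn out to be linearly ordered by implication.

\begin{corollary}\label{cor: monotone}
Suppose that $\aleph_\omega$ is a strong limit and that $m\leq n<\omega$. Then $(\aleph_{\omega+1},\aleph_\omega)\chang(\aleph_{n+1},\aleph_n)$ implies $(\aleph_{\omega+1},\aleph_\omega)\chang(\aleph_{m+1},\aleph_m)$.
\end{corollary}
\begin{proof}
Let $\vec B$ be a list on $\aleph_\omega$. By Corollary~\ref{cor: kurepa}, some set $Y$ of size $\aleph_n$ includes $B_\gamma$ for $\aleph_{n+1}$ ordinals $\gamma$. The countable subsets of $Y$, ordered by inclusion, have a cofinal family of size $\aleph_n$. So one countable set includes $B_\gamma$ for $\aleph_{n+1}$ ordinals $\gamma$. Any $\aleph_{m+1}$ of these ordinals form an $\aleph_{m+1}$-crowded set, and Corollary~\ref{cor: kurepa} applies again.
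\end{proof}

Recall that a map between directed sets is a \emph{Tukey map} if preimages of bounded sets are bounded. Two directed sets are \emph{Tukey equivalent} if there are Tukey maps in both directions.

\begin{theorem}\label{thm: aleph omega}
Suppose that $\aleph_\omega$ is a strong limit. The following are equivalent:
\begin{enumerate}
\item $(\aleph_{\omega+1},\aleph_\omega)\chang(\aleph_1,\aleph_0)$.
\item $(\aleph_{\omega+1},\aleph_\omega)\chang(\aleph_{n+1},\aleph_n)$ for some $n<\omega$.
\item $\KH_{\aleph_\omega}$ fails.
\item Every family of $\aleph_{\omega+1}$ countable subsets of $\aleph_\omega$ has an uncountable subfamily with countable union.
\item Every family of $\aleph_{\omega+1}$ countable subsets of $\aleph_\omega$ has uncountably many traces on some countable set.
\item The directed sets $[\aleph_\omega]^{\leq\aleph_0}$ and $[\aleph_{\omega+1}]^{\leq\aleph_0}$, ordered by inclusion, are not Tukey equivalent.
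\end{enumerate}
\end{theorem}
\begin{proof}
Statements (1) and (2) are equivalent by Corollary~\ref{cor: monotone}, and (2) and (3) by Corollary~\ref{cor: full kurepa}. Statement (4) says that there is no $\aleph_1$-sparse list, so it is equivalent to (1) by Corollary~\ref{cor: kurepa}. Plainly (4) implies (5), and the converse follows from Lemma~\ref{lem: branches}.

The inclusion map of $[\aleph_\omega]^{\leq\aleph_0}$ into $[\aleph_{\omega+1}]^{\leq\aleph_0}$ is a Tukey map. If $\vec B$ is $\aleph_1$-sparse, then $x\mapsto\bigcup_{\gamma\in x}B_\gamma$ is a Tukey map in the other direction. Conversely, if $\varphi$ is a Tukey map in that direction, then the sets $B_\gamma=\varphi(\{\gamma\})$ form an $\aleph_1$-sparse list. So (4) and (6) are equivalent.
\end{proof}

In particular, the family requested by Erd\H os and Hajnal exists precisely when Chang's Conjecture for $\aleph_\omega$ fails.

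We give two applications. The first concerns the space $(2^{\aleph_\omega})_\delta$, which is $2^{\aleph_\omega}$ with the countable box topology. A space has \emph{Noetherian type at most $\aleph_1$} if it has a base in which every member is contained in only countably many members. Soukup proved that under $\GCH$ and $(\aleph_{\omega+1},\aleph_\omega)\chang(\aleph_1,\aleph_0)$ the space $(2^{\aleph_\omega})_\delta$ has no such base; see \cite{KMS}, where this problem is connected with sparse families. The converse now follows.

\begin{corollary}
Assume $\GCH$. Then $(2^{\aleph_\omega})_\delta$ has Noetherian type at most $\aleph_1$ if and only if $(\aleph_{\omega+1},\aleph_\omega)\chang(\aleph_1,\aleph_0)$ fails.
\end{corollary}
\begin{proof}
One direction is Soukup's theorem. For the other, let $\vec B$ be $\aleph_1$-sparse and let $\langle x_\gamma\mid\gamma<\aleph_{\omega+1}\rangle$ enumerate the countable subsets of $\aleph_\omega$. The sets $B_\gamma\cup x_\gamma$ form an $\aleph_1$-sparse list which is cofinal in $[\aleph_\omega]^{\leq\aleph_0}$. So the sets $[p]=\{f\mid p\subseteq f\}$, for $p\colon B_\gamma\cup x_\gamma\to2$, form a base. We have $[q]\subseteq[p]$ only if $p\subseteq q$. For a given $q$, sparseness leaves only countably many such $p$.
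\end{proof}

The second application is that Chang's Conjecture for $\aleph_\omega$ passes down to inner models with the countable covering property.

\begin{corollary}
Let $V\subseteq W$ be transitive models of $\ZFC$ with the same ordinals, the same $\aleph_\omega$ and the same $\aleph_{\omega+1}$. Suppose that $\aleph_\omega$ is a strong limit in $V$, and that every countable set of ordinals in $W$ is covered by a set which is countable in $V$. If $(\aleph_{\omega+1},\aleph_\omega)\chang(\aleph_1,\aleph_0)$ holds in $W$, then it holds in $V$.
\end{corollary}
\begin{proof}
Otherwise $V$ has an $\aleph_1$-sparse list $\vec B$. By covering, every countable set in $W$ includes $B_\gamma$ for only countably many $\gamma$. This contradicts Chang's Conjecture in $W$, by the first paragraph of the proof of Theorem~\ref{thm: main}, which uses no cardinal arithmetic.
\end{proof}

So if $\aleph_\omega$ is a strong limit and Chang's Conjecture fails there, no proper forcing that preserves $\aleph_\omega$ and $\aleph_{\omega+1}$ can make it true.

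The consistency of $(\aleph_{\omega+1},\aleph_\omega)\chang(\aleph_2,\aleph_1)$ is a well-known open problem. When $\aleph_\omega$ is a strong limit, the proof of Corollary~\ref{cor: monotone} turns it into the following question.

\begin{question}
Is it consistent that $\aleph_\omega$ is a strong limit and every family of $\aleph_{\omega+1}$ countable subsets of $\aleph_\omega$ has $\aleph_2$ members inside one countable set?
\end{question}

\section{Consistency results}\label{sec: consistency}

We now use ultrafilters to produce crowded sets. The conventions of Section~\ref{sec: equivalents} about $\lambda$, $\theta$ and $\kappa_i$ remain in force.

\subsection{Chang's Conjecture from ultrafilters}

Let $j\colon V\to N$ be the ultrapower embedding by a countably complete ultrafilter, with $N$ transitive. For a regular uncountable cardinal $\eta$, let
\[c(\eta)=\cf^N(\sup j[\eta]).\]
In $V$, the ordinal $c(\eta)$ has the same cofinality as $\sup j[\eta]$, namely $\eta$. The following lemma is a form of Ketonen's covering theorem \cite{Ketonen}. We include its short proof.

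\begin{lemma}[Ketonen]\label{lem: ketonen}
The least $N$-cardinality of a set $D\in N$ with $j[\eta]\subseteq D$ is $c(\eta)$.
\end{lemma}
\begin{proof}
Let $\delta=\sup j[\eta]$. If $j[\eta]\subseteq D\in N$ then $D\cap\delta$ is cofinal in $\delta$, so $|D|^N\geq c(\eta)$.

For the other inequality, fix $g\colon\eta\to\eta$ which takes every value on a stationary set of ordinals of countable cofinality. Let $E\in N$ be a club in $\delta$ of order type $c(\eta)$. For club many $\alpha<\eta$, the set $E$ is cofinal in $\sup j[\alpha]$. If such an $\alpha$ has countable cofinality, then $j(\alpha)=\sup j[\alpha]\in E$. Hence for every $\xi<\eta$ there is $\alpha$ with $g(\alpha)=\xi$ and $j(\alpha)\in E$, and then $j(\xi)=j(g)(j(\alpha))$. So $j[\eta]$ is covered by $j(g)[E]$, which belongs to $N$ and has size at most $c(\eta)$ there.
\end{proof}

\begin{lemma}\label{lem: embedding}
Let $j\colon V\to N$ be the ultrapower embedding by a $\theta^+$-complete ultrafilter. Let $\kappa\leq\lambda$ be a cardinal with $c(\lambda^+)<j(\kappa)$, and let $\theta\leq\nu_0<\crit j$. Then there is a cardinal $\nu\in[\nu_0,\kappa)$ such that there is no $\nu^+$-sparse list on $\lambda$.
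\end{lemma}
\begin{proof}
Suppose not. By Lemma~\ref{lem: merge} there is a list $\vec B$ which is $\nu^+$-sparse for all cardinals $\nu\in[\nu_0,\kappa)$. Write $j(\vec B)=\langle B^*_\gamma\mid\gamma<j(\lambda^+)\rangle$. In $N$, this list is $\mu^+$-sparse for all cardinals $\mu\in[\nu_0,j(\kappa))$.

A set that covers $j[\lambda^+]$ also covers $j[\kappa_i]$, so $c(\kappa_i)\leq c(\lambda^+)$ by Lemma~\ref{lem: ketonen}. These two ordinals have different cofinalities in $V$, so the inequality is strict. Since $c(\lambda^+)$ has cofinality $\lambda^+>\theta$ in $V$, we get
\[\mu:=\sup_{i<\theta}c(\kappa_i)<c(\lambda^+)<j(\kappa).\]
Note that $\mu$ is a cardinal of $N$. Also $\mu\geq\lambda\geq\nu_0$, because $c(\kappa_i)\geq\kappa_i$ and $\nu_0<\crit j\leq\kappa$.

Choose $Y_i\in N$ with $j[\kappa_i]\subseteq Y_i$ and $|Y_i|^N=c(\kappa_i)$. As $N$ is closed under $\theta$-sequences, the set $Y=\bigcup_{i<\theta}Y_i$ belongs to $N$ and $|Y|^N\leq\mu$. Let
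\[D=\{\gamma<j(\lambda^+)\mid B^*_\gamma\subseteq Y\}\in N.\]
For $\gamma<\lambda^+$ we have $|B_\gamma|\leq\theta<\crit j$, and so $B^*_{j(\gamma)}=j[B_\gamma]\subseteq Y$. Thus $j[\lambda^+]\subseteq D$, and Lemma~\ref{lem: ketonen} gives $|D|^N\geq c(\lambda^+)>\mu$. In $N$, therefore, $D$ includes a $\mu^+$-crowded set for $j(\vec B)$. This is a contradiction.
\end{proof}

\begin{theorem}\label{thm: ultrafilter}
Let $\lambda$ be a singular strong limit cardinal.
\begin{enumerate}
\item If $\lambda^+$ carries a uniform $(\cf\lambda)^+$-complete ultrafilter, then $(\lambda^+,\lambda)\chang(\nu^+,\nu)$ for some infinite $\nu<\lambda$.
\item If $\cf\lambda<\kappa<\lambda$ and $\kappa$ is $\lambda^+$-strongly compact, then $(\lambda^+,\lambda)\chang(\nu^+,\nu)$ for unboundedly many $\nu<\kappa$.
\end{enumerate}
\end{theorem}
\begin{proof}
In both cases we verify the hypothesis of Lemma~\ref{lem: embedding} and then apply Corollary~\ref{cor: kurepa}.

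For (1), let $j$ be the ultrapower embedding. By uniformity, $\sup j[\lambda^+]\leq[\mathrm{id}]<j(\lambda^+)$. So $c(\lambda^+)$ is a regular cardinal of $N$ below $j(\lambda^+)$. As $j(\lambda)$ is singular in $N$, we have $c(\lambda^+)<j(\lambda)$. Use the lemma with $\kappa=\lambda$ and $\nu_0=\theta$.

For (2), let $j$ be the ultrapower embedding by a fine $\kappa$-complete ultrafilter on $\mathcal P_\kappa(\lambda^+)$. Then $\crit j=\kappa$, and $[\mathrm{id}]$ covers $j[\lambda^+]$ and has size less than $j(\kappa)$ in $N$. So $c(\lambda^+)<j(\kappa)$, and the lemma applies to every $\nu_0\in[\theta,\kappa)$.
\end{proof}

\begin{remark}
Golshani \cite{Golshani} showed that $\KH_\lambda$ fails for every $\lambda$ above a supercompact cardinal. By Theorem~\ref{thm: ultrafilter} and Corollary~\ref{cor: full kurepa}, when $\lambda$ is a strong limit of countable cofinality, a uniform countably complete ultrafilter on $\lambda^+$ is enough.
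\end{remark}

\subsection{Down to \texorpdfstring{$\aleph_\omega$}{aleph omega}}

Preservation of Chang's Conjecture at singular cardinals by small forcing was studied in \cite{Hayut,EH2018,EH2021}. In terms of lists the argument is very short.

\begin{lemma}\label{lem: small forcing}
Suppose that $\theta=\omega$ and that there is no $\tau$-sparse list on $\lambda$. Let $\mathbb P$ be a forcing notion of size less than $\lambda$ which preserves the regularity of $\tau$. Then $\mathbb P$ forces that there is no $\tau$-sparse list on $\lambda$.
\end{lemma}
\begin{proof}
The forcing preserves $\lambda^+$, and $\lambda$ remains a strong limit of countable cofinality. We may assume that $\mathbb P\in H$. Let $G\subseteq\mathbb P$ be generic, let $\vec B\in V[G]$ be a list, and fix in $V$ a sequence $\langle\dot B_\gamma\mid\gamma<\lambda^+\rangle$ of names for its entries. In $V$ put
\[c_\gamma(n)=\{(p,\xi)\in\mathbb P\times\kappa_n\mid p\Vdash\xi\in\dot B_\gamma\}\in H.\]
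By assumption there is $Z\in V$ of size $\tau$ such that $\{c_\gamma(n)\mid\gamma\in Z,\ n<\omega\}$ has size less than $\tau$. The set $B_\gamma\cap\kappa_n$ is determined by $c_\gamma(n)$ and $G$. So in $V[G]$ the set $\bigcup_{\gamma\in Z}B_\gamma$ is a union of fewer than $\tau$ countable sets, and $Z$ is $\tau$-crowded for $\vec B$.
\end{proof}

\begin{theorem}\label{thm: collapse}
Let $\lambda$ be a singular strong limit cardinal of countable cofinality such that $\KH_\lambda$ fails, and let $\rho<\lambda$. There is a generic extension, by a forcing of size less than $\lambda$, in which $|\rho|\leq\aleph_1$ and $(\lambda^+,\lambda)\chang(\aleph_1,\aleph_0)$.
\end{theorem}
\begin{proof}
By Corollaries~\ref{cor: full kurepa} and~\ref{cor: kurepa}, there is an infinite $\nu<\lambda$ such that no list on $\lambda$ is $\nu^+$-sparse. We may assume that $\rho>\nu^+$. Force with $\Col(\omega,\nu)$ and then with $\Col(\omega_1,\rho)$, as computed in the first extension. The iteration has a dense subset of size less than $\lambda$. The first step turns $\nu^+$ into $\aleph_1$, and the second is countably closed and so preserves it. By Lemma~\ref{lem: small forcing} there is no $\aleph_1$-sparse list on $\lambda$ in the final model. Now apply Corollary~\ref{cor: kurepa} there.
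\end{proof}

\begin{theorem}\label{thm: strongly compact}
Let $\kappa$ be strongly compact.
\begin{enumerate}
\item If $\rho^{+\omega}$ is a strong limit for some $\rho\geq\kappa$, then in a generic extension $\aleph_\omega$ is a strong limit and $(\aleph_{\omega+1},\aleph_\omega)\chang(\aleph_1,\aleph_0)$.
\item With no assumption on cardinal arithmetic, $(\beth_\omega^+,\beth_\omega)\chang(\aleph_1,\aleph_0)$ holds in a generic extension.
\end{enumerate}
\end{theorem}
\begin{proof}
For (1) let $\lambda=\rho^{+\omega}$. For (2) let $\rho=\kappa$ and $\lambda=\beth_\omega(\kappa)$. In both cases $\KH_\lambda$ fails, by Theorem~\ref{thm: ultrafilter} and Corollary~\ref{cor: full kurepa}. Pass to the extension given by Theorem~\ref{thm: collapse}. There $\lambda$ is still a strong limit cardinal and $\lambda^+$ is preserved.

In case (1), the infinite cardinals below $\lambda$ are now $\aleph_0$, $\aleph_1$ and some of the old cardinals $\rho^{+n}$. So $\lambda=\aleph_\omega$.

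In case (2), we have $|\kappa|\leq\beth_1$ in the extension. By induction on $n$, the old $\beth_n(\kappa)$ now has size at most $\beth_{n+1}$, and so $\lambda\leq\beth_\omega$. Equality holds because $\lambda$ is an uncountable strong limit.
\end{proof}

The proof of (1) uses only a uniform countably complete ultrafilter on $\rho^{+\omega+1}$, for some $\rho$ such that $\rho^{+\omega}$ is a strong limit. By a recent theorem of You \cite{You}, $\GCH$ below a strongly compact cardinal implies $\GCH$ everywhere. So the hypothesis of (1) holds whenever $\GCH$ holds below $\kappa$.

The arithmetic hypothesis is needed because a forcing of size less than $\lambda$ cannot turn $\lambda$ into $\aleph_\omega$ unless $\lambda$ has the form $\rho^{+\omega}$. What remains of Hayut's question would be settled by a positive answer to the following.

\begin{question}
Let $\kappa$ be strongly compact and let $\lambda=\beth_\omega(\kappa)$. Is there a generic extension in which $\lambda=\aleph_\omega$ is a strong limit and there is no $\aleph_1$-sparse list on $\lambda$?
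\end{question}

\end{document}
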